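\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\ol}{\overline}
\nc{\BA}{{\mathbb A}}\nc{\BC}{{\mathbb C}}\nc{\BF}{{\mathbb F}}
\nc{\BG}{{\mathbb G}}\nc{\BZ}{{\mathbb Z}}\nc{\bA}{{\mathbf A}}
\nc{\CA}{{\mathcal A}}\nc{\CB}{{\mathcal B}}\nc{\CE}{{\mathcal E}}
\nc{\CG}{{\mathcal G}}\nc{\CH}{{\mathcal H}}\nc{\CK}{{\mathcal K}}
\nc{\CL}{{\mathcal L}}\nc{\CM}{{\mathcal M}}\nc{\CO}{{\mathcal O}}
\nc{\CW}{{\mathcal W}}
\nc{\sG}{{\mathsf G}}\nc{\sN}{{\mathsf N}}\nc{\sT}{{\mathsf T}}
\nc{\sx}{{\mathsf x}}
\nc{\fe}{{\mathfrak e}}\nc{\fg}{{\mathfrak g}}\nc{\fb}{{\mathfrak b}}
\nc{\fh}{{\mathfrak h}}\nc{\fs}{{\mathfrak s}}
\nc{\Gr}{\on{Gr}}\nc{\ord}{\on{ord}}\nc{\Res}{\on{Res}}
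\nc{\tr}{\on{tr}}\nc{\df}{\on{df}}

\begin{document}

\title[A fundamental lemma for Siegel Fourier coefficients]
{A two-sided Gaiotto-Witten superpotential and a fundamental lemma for
Fourier coefficients of Siegel modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce a comparison of relative trace formulas between Fourier
coefficients of Siegel modular forms of arbitrary degree $n$, summed over
the quadratic forms of a given determinant, and Whittaker coefficients on the
metaplectic double cover of $\on{Spin}(2n+1)$. We prove its fundamental lemma,
for the whole spherical Hecke algebra, over every local field of odd
characteristic.

The proof uses the Gaiotto-Witten superpotential on the zastava space, with
both Whittaker functions included. We show that for every simple group the
direct image of its exponential is a minimal extension at rational level.
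The same holds for a zastava space attached to the Siegel period.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Kloosterman integrals on a double cover}\label{kl}
Let $k$ be a finite field of odd order $q$, and let
$O=k[[z]]\subset F=k((z))$. We fix an additive character $\psi$ of $F$ of
conductor $O$, an integer $n\ge2$, and a unit $\epsilon\in O^\times$.
Haar measures give volume $1$ to the groups of $O$-points.

Let $G=\on{Spin}(2n+1)$ be split and pinned, with maximal torus $T$ and
opposite unipotent subgroups $N,N_-$. The simple coroots
$\alpha_1,\dots,\alpha_n$ are numbered along the Dynkin diagram, $\alpha_n$
being the long one. We write $a\in T(F)$ as $\prod\alpha_i(a_i)$.
Let $\widetilde G$ be the metaplectic double cover of $G(F)$ \cite{Ma}. It
splits canonically over $G(O)$, $N(F)$ and $N_-(F)$. Using the Steinberg
lifts $h_i(c)$ of $\alpha_i(c)$, we put
$$h(a)=\prod_{i\ \mathrm{odd}}h_i(a_i)\prod_{i\ \mathrm{even}}h_i(a_i).$$
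The Kloosterman integral of a genuine function $\tilde f$ on $\widetilde G$ is
\begin{multline*}
J(a,\tilde f)=\int_{N_-(F)\times N(F)}\tilde f(u\,h(a)\,v)\,
\psi(u_1+\dots+u_n)\\ \times\psi(\epsilon^{-1}v_1+v_2+\dots+v_n)\,du\,dv,
\end{multline*}
where $u_i,v_i$ are the simple root coordinates. These are the regular
orbital integrals of the Kuznetsov formula for $\widetilde G$.

\subsection{Siegel integrals}\label{sieg}
Let $\sG=Sp(E)$, where $E$ has the basis $e_1,\dots,e_n,e_{-n},\dots,e_{-1}$
with $\langle e_i,e_{-j}\rangle=\delta_{ij}$ and
$\langle e_i,e_j\rangle=\langle e_{-i},e_{-j}\rangle=0$ for $i,j>0$.
Let $\sN$ be the upper unitriangular subgroup, and write $v_i$ for the
$(i,i+1)$ entry of $v\in\sN$. For $A\in GL_n$ let $l(A)$ be the element of
the Siegel Levi subgroup acting by $A$ on $\langle e_1,\dots,e_n\rangle$.
For a symmetric matrix $R$ let $u(R)$ fix the $e_{-j}$ and send $e_j$ to
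$e_j+\sum_iR_{ij}e_{-i}$.

To $a\in T(F)$ we attach the quadratic form
$$b=\on{diag}\Big(\epsilon a_1,\frac{a_2}{a_1},\dots,
\frac{a_{n-1}}{a_{n-2}},\frac{a_n^2}{a_{n-1}}\Big)$$
and the right $\sG(O)$-invariant function on $\sG(F)$ given by
$$\Phi_a\big(u(R)l(A)\big)=\begin{cases}
\psi(-\tr b^{-1}R)&\text{if }{}^t\!AbA\in GL_n(O),\\
0&\text{otherwise.}\end{cases}$$
This is the unramified test function of the {\em Siegel period}: the Fourier
coefficient of index $b^{-1}$, integrated over $SO(b)$. For $f$ in the
spherical Hecke algebra $\CH$ of $\sG(F)$ we put
$$I(a,f)=\int_{\sN(F)}(\Phi_a*f)(v)\,\psi(2v_1+\dots+2v_{n-1}+v_n)\,dv.$$
These are the regular orbital integrals of the relative trace formula which
pairs the Siegel period with the Whittaker coefficient.

\subsection{The fundamental lemma}\label{fl}
The dual group of $\widetilde G$ has type $B_n$, and its adjoint quotient is
the dual group $SO(2n+1)$ of $\sG$. Hence there is an embedding
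$f\mapsto\tilde f$ of $\CH$ into the genuine spherical Hecke algebra of
$\widetilde G$ which preserves Satake transforms (see~\S\ref{satake}).

Define $\Gamma:F^\times\to\BC^\times$ by
$\Gamma(c)=\sum_{r\in O/cO}\psi(r^2/c)$ for $c\in O$, and
$\Gamma(z^2c)=q\Gamma(c)$. Thus $\Gamma(c)$ is $|c|^{-1/2}$ times a Weil
index. The transfer factor is
$$\Delta(a)=\prod_{i=1}^{n-1}\Gamma\big((-1)^{i+1}a_i\big).$$

\begin{Thm}\label{main}
For all $f\in\CH$ and $a\in T(F)$ we have $J(a,\tilde f)=\Delta(a)\,I(a,f)$.
\end{Thm}

In the Appendix we deduce an identity between Siegel periods and products of
two metaplectic Whittaker coefficients over global function fields.

\subsection{The two-sided superpotential}
Now let $G$ be any split almost simple simply connected group whose center
has order prime to $q$. Braverman, Dobrovolska and Finkelberg \cite{BDF} wrote
the Gaiotto-Witten superpotential on the open zastava space in terms of the
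boundary equation $F_\alpha$ and one of two Whittaker functions $\chi_\pm$.
Using \cite{G}, they showed that at irrational level the direct image of its
exponential to the configuration space is a minimal extension.

We keep both $\chi_+$ and $\chi_-$, and take the level to be rational, that
is, we apply a character of $k^\times$ to $F_\alpha$. The exponential sums
along the fibers are then metaplectic Kloosterman integrals.
In \S\ref{zas} we construct a morphism $\pi:Z\to\CB$ and an $\ell$-adic
complex $\CL$ on $Z$ in two cases: (K), the Kloosterman case for $G$, and
(S), the Siegel case. Both include a Hecke modification at $0\in\BA^1$.
The base $\CB$ parametrizes colored divisors together with jets of units along
them. Let $\CB^\circ\subset\CB$ be the locus where the divisor is
multiplicity free and avoids $0$.

\begin{Thm}\label{geom}
In both cases {\rm(K)} and {\rm(S)}:
\begin{enumerate}
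\item The morphism $\pi_!\CL\to\pi_*\CL$ is an isomorphism.
\item $\pi_!\CL[\dim Z]$ is a pure perverse sheaf. It is the minimal extension
of its restriction to $\CB^\circ$.
\end{enumerate}
\end{Thm}

Over $\CB^\circ$ the identity of Theorem~\ref{main} reduces to the classical
evaluation of Sali\'e sums. Theorem~\ref{geom} extends it to all of $\CB$.

\subsection{Relation with the works of Jacquet, Mao, Ng\^o and Do}
In degree $1$, sums over binary quadratic forms are related to products of
two coefficients of a form of half-integral weight by the Katok-Sarnak formula
\cite{KS}. Jacquet \cite{J1} obtained relations of this kind from a
comparison of trace formulas. In degree $2$, the Siegel period is the subject
of B\"ocherer's conjecture, proved in \cite{FM}. There $\on{Spin}(5)=Sp(4)$,
and our comparison is of the kind that Mao and Rallis \cite{MR} derive from
the Weil representation. For $n\geq3$ we have not found the comparison in the
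literature, even as a conjecture.

The closest earlier result concerns Jacquet's comparison \cite{J2} of
$GL(n)/O(n)$ with the double cover of $GL(n)$. Its fundamental lemma for the
unit element was proved by Mao \cite{M} for $n=3$, and by Do \cite{Do} for all
$n$ in positive characteristic. The idea of proving Kloosterman identities by
minimal extension is due to Ng\^o \cite{N1,N2}, and Do follows it. Their
proofs of the minimal extension property are specific to $GL(n)$. A different
method, based on Fourier transforms, was recently applied by Mao and Wan
\cite{MW} to the Friedberg-Jacquet comparison.

Our proof of Theorem~\ref{geom}(1) adapts the equivariance argument of
\cite{FGV}. The proof of (2) uses the hyperplane sections of semi-infinite
orbits from \cite{MV}. Sakellaridis and Wang \cite{SW} use them in the same
way for spherical varieties without roots of type $N$. The Siegel variety has
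$n-1$ such roots, and they are the source of the double cover.

\subsection{Remark}
We do not treat local fields of characteristic zero or singular orbits, and we
do not prove smooth transfer. For this reason the identity in the Appendix
is restricted to test functions with regular support at the ramified places.

\section{Recollections and preliminaries}

\subsection{Notations}\label{nota}
Let $n$ be the rank of $G$, $\Lambda$ its coroot lattice, and $\Lambda_+$ the
monoid spanned by the $\alpha_i$. We write $\beta\ge0$ for
$\beta\in\Lambda_+$. Simple roots and fundamental weights are
$\check\alpha_i$ and $\check\omega_i$, so that $a_i=\check\omega_i(a)$.
The invariant form on $\Lambda$ gives short coroots square length $2$, and
$d_i=\alpha_i\cdot\alpha_i/2$. Simple root subgroups are denoted
$\sx_{\pm i}$. We identify $\ol{\mathbb Q}_\ell$ with $\BC$.

In each of the two cases we have a group $\sG$ with Borel subgroup $\sT\sN$,
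and we put $Y=\sG/\sN$, with base point $y$. Let $\ol Y$ be the closure of $Y$
in the sum of the fundamental representations. Let $\Psi_Y\to Y$ be the
equivariant $\BG_a^n$-torsor defined by the simple root coordinates of $\sN$,
with base point $\tilde y$. We also have:
\begin{itemize}
\item a homogeneous space $X$, open in an affine $\sG$-variety $\ol X$;
\item an equivariant torsor $\Psi_X\to X$ under a vector group;
\item points $\tilde\xi_a\in\Psi_X$ over $\xi_a\in X$, for $a\in T$;
\item invariant functions $\delta_i$ on $\ol X\times\ol Y$ with
$\delta_i(\xi_a,y)=a_i$.
\end{itemize}

(K) Here $\sG=G$ and $X=G/N_-$. We define $\ol X,\Psi_X$ as for $Y$, and
$\tilde\xi_a$ is the class of $a^{-1}$. The function $\delta_i(gN_-,g'N)$ is
the $i$-th principal minor of $g^{-1}g'$.

(S) Here $G=\on{Spin}(2n+1)$, $\sG=Sp(E)$ and $\epsilon\in k^\times$. A point
of $X$ is a symmetric form $B$ on $E$ with Lagrangian radical, together with
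$\varpi\in\Lambda^nE^*$ such that $\Lambda^nB=\epsilon\,\varpi\otimes\varpi$.
Let $\ol X$ be the closure of $X$ in $\on{Sym}^2E^*\oplus\Lambda^nE^*$.
The points with radical $E_-=\langle e_{-1},\dots,e_{-n}\rangle$ form a
subvariety $X_-$, and $X$ is induced from $X_-$. We let $\Psi_X$ be induced
from $X_-\times\BG_a$, where $l(A)$ acts trivially on $\BG_a$ and $u(R)$ acts
by adding $\tr(B^{-1}R)$; here $B$ is viewed as a form on $E/E_-$.
The point $\xi_a\in X_-$ has $B=b$ and $\varpi(e_1\wedge\dots\wedge e_n)=a_n$,
and $\tilde\xi_a=(\xi_a,0)$. Finally, at the point $((B,\varpi),gy)$,
$$\delta_i=\epsilon^{-1}\det\big(B(ge_j,ge_{j'})\big)_{j,j'\le i}\quad(i<n),
\qquad\delta_n=\varpi(ge_1\wedge\dots\wedge ge_n).$$

In both cases there is an \'etale isogeny $\sigma:\sT\to T$ with
\begin{equation}\label{equiv}
t^{-1}\tilde\xi_a=\tilde\xi_{a\sigma(t)}.
\end{equation}
We use it to embed the coroot lattice $\Lambda'$ of $\sG$ into $\Lambda$.
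The simple coroots of $\sG$ are then $(2/m_i)\alpha_i$, where $m_i=1$ in case
(S) for $i<n$, and $m_i=2$ otherwise. Let $m:\Lambda\to\BZ$ be linear with
$m(\alpha_i)=m_i$. Its restriction to $\Lambda'$ is the sum of the positive
roots of $\sG$.

We fix a linear form $\theta$, with all coefficients in $k^\times$, on the
product of the structure groups of $\Psi_X$ and $\Psi_Y$. We also fix an open
subset $0\in C\subset\BA^1$ and a nowhere vanishing $1$-form $\omega$ on $C$.

\begin{Lem}\label{basic}
{\rm(a)} The map $(g,a)\mapsto(g\xi_a,gy)$ is an isomorphism of $\sG\times T$
onto $\{\prod\delta_i\ne0\}\subset\ol X\times\ol Y$.

{\rm(b)} Let $\sN^i$ be the unipotent radical of the $i$-th minimal parabolic.
The locus in $X$ where $\delta_j(\cdot,y)\ne0$ for all $j\ne i$ is
$\sN^i\times X_i$. Here $X_i$ is an $\sx_i$-stable subvariety containing all
the $\xi_a$.

{\rm(c)} Let $\Sigma\subset C(\bar k)$ be finite, with semilocal ring
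$O_\Sigma\subset\bar k(z)$. Suppose that $\phi\in\ol X(O_\Sigma)$ lies
generically in $X$, but $\phi\notin X(O_\Sigma)$. Then there is a
one-parameter subgroup $\rho_s\in\sG(O_\Sigma)$, $s\in\BG_a$, which fixes
$\phi$ and translates the fiber of $\Psi_X$ by $sc$, where
$\sum_{x\in\Sigma}\Res_x\theta(c)\omega\ne0$. The same holds for $Y$.
\end{Lem}

\begin{proof}
The product $\prod\delta_i$ vanishes outside $X\times Y$. In case (K), parts
(a) and (b) describe the open cells of a Borel and of a parabolic subgroup.

Consider case (S). If $\delta_n(\cdot,y)\ne0$, the radical of $B$ is
transversal to $\langle e_1,\dots,e_n\rangle$. A unique element of the upper
Siegel unipotent subgroup moves it to $E_-$. Gram-Schmidt orthogonalization
then gives (a), and (b) for $i<n$; in the latter case $X_i\subset X_-$
consists of the forms which are diagonal except for one $2\times2$ block.

For $i=n$ let $E'$ be the $B$-orthogonal complement of
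$\langle e_1,\dots,e_{n-1}\rangle$. It contains the radical, so its symplectic
annihilator is isotropic and dual to $\langle e_1,\dots,e_{n-1}\rangle$.
A unique element of $\sN^n$ moves this annihilator to
$\langle e_{-1},\dots,e_{1-n}\rangle$ and makes $e_1,\dots,e_{n-1}$
orthogonal. These two conditions define $X_n$.

(c) We may translate $\phi$ by $\sG(O_\Sigma)$. For $Y$ we may thus assume
that $\phi=ty$, where $t\in\sT(\bar k(z))$ has $\ord_xt\ge0$ for all
$x\in\Sigma$, not always $0$. Then $\langle\ord_xt,\check\beta\rangle>0$ for
some $x$ and some simple root $\check\beta$ of $\sG$, say the $i$-th one.
The element $\sx_i(sr)$ fixes $\phi$ and translates the $i$-th coordinate of
the fiber by $\pm sr/\check\beta(t)$. Choose $r\in O_\Sigma$ so that
$r/\check\beta(t)$ has a simple pole at $x$ and no other pole in $\Sigma$.
The space $G/N_-$ is treated in the same way.

In case (S) we may assume that the radical is $E_-$. Then $B$ is integral and
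$B^{-1}$ is not. Take $\rho_s=u(sR)$ with $R$ integral and such that
$\tr(B^{-1}R)$ has exactly one pole in $\Sigma$, a simple one.
\end{proof}

\subsection{Semi-infinite orbits}\label{semi}
Let $S^\mu=\sN((z))z^\mu\subset\Gr_\sG$. For dominant $\nu\in\Lambda'$ let
$\Gr^{-\nu}=\sG[[z]]z^{-\nu}$; it has dimension $m(\nu)$. We use the following
facts \cite[\S3]{MV}, \cite[\S5.3]{Z}.
\begin{enumerate}
\item $\ol{S^\mu}=\bigcup_{\mu'\le\mu}S^{\mu'}$, and
$\ol{S^\mu}\setminus S^\mu$ is a hyperplane section of $\ol{S^\mu}$.
\item $S^{-\mu}$ meets $\ol{\Gr^{-\nu}}$ only if $\mu\le\nu$. For $\mu=\nu$
the intersection is one point.
\item Let $\mu$ be the $i$-th simple coroot of $\sG$. Projection from the
$i$-th minimal parabolic to its Levi defines a morphism
$p_i:\bigcup_{r\ge0}S^{-r\mu}\to\Gr_{SL_2}$. It sends distinct orbits
$S^{-r\mu}$ to distinct semi-infinite orbits. On $S^0$ it records the polar
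part of $v_i$.
\end{enumerate}

\subsection{The central extension}\label{ext}
For a $k$-algebra $R$ and a monic $P\in R[z]$, let $\CO_P$ be the $P$-adic
completion of $R[z]$, and let $\CK_P=\CO_P[1/P]$. The loop group $G(\CK_P)$
has a central extension by $\BG_m$ of level one, algebraic in $(R,P)$; see
\cite[\S12]{BD}, \cite{TZ}, \cite[\S3.1]{FL}. It splits canonically over
$G(\CO_P)$ and $N_\pm(\CK_P)$. It is compatible with enlarging the divisor
$P=0$ and with disjoint unions of divisors. Over a finite field it is the
product, pushed out by the norm maps, of Matsumoto's extensions attached to
the tame symbols $(\ ,\ )$ at the zeros of $P$.

We put $w_i(c)=\sx_i(c)\sx_{-i}(-1/c)\sx_i(c)$ and $h_i(c)=w_i(c)w_i(-1)$.
Over a local field we have \cite{Ma}
\begin{equation}\label{stein}
\begin{gathered}
h_i(c)h_i(c')=(c,c')^{d_i}h_i(cc'),\qquad
[h_i(c),h_j(c')]=(c,c')^{\alpha_i\cdot\alpha_j},\\
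w_i(1)h_j(c)w_i(-1)=h_j(c)\,h_i(c^{-\langle\alpha_j,\check\alpha_i\rangle}).
\end{gathered}
\end{equation}
For general $G$ we let $h(a)$ be the product of the $h_i(a_i)$ in a fixed
order.

Fix a dominant $\lambda\in\Lambda'$, and put
$\lambda_i=\langle\lambda,\check\omega_i\rangle$. Let $H_\lambda$ be the
closure of $\sG[[z]]z^{-\lambda}\sG[[z]]$ in $\sG((z))$. In case (S) let
$\CA_\lambda$ be its intersection complex. In case (K) fix a character $\chi$
of $k^\times$, with Kummer sheaf $\CL_\chi$, and assume that the order of
$\chi$ divides $\lambda\cdot\Lambda$. Then the preimage of the open double
coset in the central extension carries a bi-equivariant rank one local system
with monodromy $\CL_\chi$ along $\BG_m$ \cite[\S2.1]{FL}. We let
$\CA_\lambda$ be its minimal extension.

In both cases $\CA_\lambda$ is placed in degree $0$ on the open stratum, with
Frobenius trace $1$ at $z^{-\lambda}$, respectively $h(z^{-\lambda})$.
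On the stratum $\nu<\lambda$ it lives in degrees $<m(\lambda-\nu)$.

\section{Zastava spaces}\label{zas}

\subsection{The base}
Fix $\alpha=\sum r_i\alpha_i\in\Lambda_+$ and a large integer $M$. A point of
$\CB$ consists of monic polynomials $Q_i$ of degrees $r_i$ with zeros in $C$,
together with units $U_i$ modulo $P^M$, where $P=z\prod Q_i$. Thus $\CB$ is
smooth over the configuration space $C^\alpha$, of relative dimension
$D=nM\deg P$. The open set $\CB^\circ$ is defined by $P$ being squarefree.
After lifting the $U_i$ to $\CO_P$, we get $a\in T(\CK_P)$ with
$$a_i=z^{-\lambda_i}Q_iU_i.$$

\subsection{The compactified zastava}\label{comp}
Let $\ol Z\to\CB$ classify the pairs $(g_1,g_2)$ of points of the
Beilinson-Drinfeld Grassmannian $\sG(\CK_P)/\sG(\CO_P)$ such that:
\begin{itemize}
\item $\phi_1=g_1^{-1}\xi_a\in\ol X(\CO_P)$ and
$\phi_2=g_2^{-1}y\in\ol Y(\CO_P)$;
\item $\gamma=g_1^{-1}g_2$ lies in $\sG(\CO_P[1/z])$, and its expansion at $0$
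lies in $H_\lambda$.
\end{itemize}
Let $\jmath:Z\hookrightarrow\ol Z$ be the open subscheme where
$\phi_1\in X(\CO_P)$ and $\phi_2\in Y(\CO_P)$, and let $\pi:Z\to\CB$ be the
projection.

By Lemma~\ref{basic}(a), the matrix entries of $g_1^{\pm1}$ are polynomials in
the coordinates of $(\phi_1,\gamma\phi_2)$, divided by a power of $\prod a_i$.
So the poles of $g_1,g_2$ are bounded independently of $M$, and $\ol Z$ is
projective over $\CB$. For large $M$, conjugation by $g_1$ takes any
$t\in\sT(\CO_P)$ with $t\equiv1\pmod{P^M}$ into $\sG(\CO_P)$. By \eqref{equiv}
the definition is therefore independent of the lifts of the $U_i$.

For any $\phi_1,\phi_2,\gamma$ with the above integrality properties,
$z^{\lambda_i}\delta_i(\phi_1,\gamma\phi_2)$ has no poles. Indeed,
$\delta_i(\phi_1,\gamma\phi_2)$ is a matrix coefficient of $\gamma$ in a
representation with highest weight $\check\omega_i|_{\Lambda'}$.
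We shall construct points of $\ol Z$ as follows.

\smallskip
$(*)$ Suppose given such a triple $(\phi_1,\phi_2,\gamma)$ and factorizations
$z^{\lambda_i}\delta_i(\phi_1,\gamma\phi_2)=Q_iU_i$ with
$U_i\in\CO_P^\times$. Then there is a unique $g_1\in\sG(\CK_P)$ with
$(\phi_1,\gamma\phi_2)=g_1^{-1}(\xi_a,y)$, and $(g_1,g_1\gamma)$ is a point of
$\ol Z$.

\subsection{The superpotential}
On $Z$ the point $g_1^{-1}\tilde\xi_a\in\Psi_X(\CK_P)$ differs from an
$\CO_P$-point by a vector $\fe_X$ with entries in $\CK_P/\CO_P$. We define
$\fe_Y$ similarly, and put
$$\fe=(\fe_X,\fe_Y),\qquad\CW=\Res_{P=0}\theta(\fe)\,\omega.$$
Explicitly, with a suitable choice of signs, $\fe_Y=(v_i)$ when
$g_2=v\in\sN(\CK_P)$. In case (K) we have $\fe_X=(u_i)$ when $g_1=(ua)^{-1}$
with $u\in N_-(\CK_P)$. In case (S) we have $\fe_X=-\tr(b^{-1}R)$ when
$g_1=u(R)l(A)$. We take $M$ larger than the pole orders of $\fe$.

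In case (K) the element $\hat\gamma=u\,h(a)\,v$ lifts $\gamma$ to the central
extension. It is defined up to multiplication by $G(\CO_P)$ on both sides.
In case (S) we put $\hat\gamma=\gamma$. As in \S\ref{comp}, for large $M$
neither $\fe$ nor the double coset of $\hat\gamma$ depends on the lifts of the
$U_i$. Fix a nontrivial character $\psi_0$ of $k$, with Artin-Schreier sheaf
$\CL_{\psi_0}$, and put
$$\CL=\CW^*\CL_{\psi_0}\otimes\hat\gamma^*\CA_\lambda.$$

In case (K) with $\lambda=0$ and $C=\BA^1$, the locus $U=1$ in $Z$ is the open
zastava of degree $\alpha$. The two halves of $\CW$ are the functions
$\chi_\pm$ of \cite{BDF}, and the unit defined by $\hat\gamma$ plays the role
of $F_\alpha$.

\begin{Lem}\label{smooth}
The scheme $Z$ has pure dimension $d=D+m(\alpha)$, and $\CL[d]$ is a pure
perverse sheaf. Up to Tate twist, its Verdier dual is obtained by inverting
$\psi_0$ and $\chi$.
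\end{Lem}

\begin{proof}
Let $Z'\to Z$ be the torsor of trivializations of the first bundle on a large
finite neighborhood of $0$. Then $\gamma$ defines a morphism
$Z'\to\ol{\Gr^{-\lambda}}$, and we claim that it is smooth. Over an Artin
local ring, $\CO_P$ depends only on the reduction of $P$. Given a lifting of
$\gamma$ along a surjection of such rings, we lift $\phi_1,\phi_2$ using the
smoothness of $X$ and $Y$. The Weierstrass theorem and $(*)$ then give a
lifting of the point of $Z'$. This proves the claim.

It remains to compute the tangent space of $Z$ at a $\bar k$-point where
$\gamma$ is in the open stratum. Let $\fg$ and $\fb$ be the Lie algebras of
$\sG$ and $\sT\sN$, and let $\fh_a$ be that of the stabilizer of $\xi_a$. Then
$\fg(\CK_P)=\fh_a\oplus\fb(\CK_P)$. Put
$$\fg_j=\on{Ad}(g_j)\fg(\CO_P),\qquad\fs_1=\fh_a\cap\fg_1,\qquad
\fs_2=\fb(\CK_P)\cap\fg_2.$$
By \eqref{equiv}, a first order variation of $a$ can be undone by translating
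$g_1,g_2$ by $\sT$. So, modulo the $D$ directions coming from $\sT(\CO_P)$, a
tangent vector consists of a displacement of $g_1$ along $\fh_a$ and one of
$g_2$ along $\fb(\CK_P)$. They must preserve the relative position, which
means that their difference lies in $\fg_1+\fg_2$. All such displacements
occur, by $(*)$. They form the space $(\fg_1+\fg_2)/(\fs_1\oplus\fs_2)$.

We have $\dim(\fg_1+\fg_2)/\fg_1=m(\lambda)$. The stabilizers in $X$ are
unimodular, so the determinant of $\fh\oplus\fb\to\fg$ is an invariant
function on $X\times Y$. It is invertible on $\sG\times T$, and has weight $m$
under the right action of $\sT$ on $Y$. Hence it is a constant multiple of
$\prod\delta_i^{m_i}$. The relative index of $\fs_1\oplus\fs_2$ in $\fg_1$ is
the total order of this function at $(\xi_a,y)$, namely $m(\alpha-\lambda)$.
Thus the tangent space has dimension $D+m(\alpha)$.
\end{proof}

\section{Cleanness (Proof of Theorem~\ref{geom}(1))}

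We work over $\bar k$. Since $\ol Z$ is proper over $\CB$, it suffices to show
that the stalk of $\jmath_*\CL$ at any $\zeta\in\ol Z\setminus Z$ vanishes.

\subsection{A correspondence}
Let $S$ be an affine \'etale neighborhood of $\zeta$ over which both bundles
are trivial on $\BA^1$; it exists by \cite{DS}. Then $g_1,g_2$ are represented
by elements of $\sG(\CO(S)[z,1/P])$. Lift the $U_i$ to polynomials. The maps
$\phi_1,\phi_2$ are then regular away from the zeros of the $U_i$.

Let $\Sigma$ be the zero set of $P$ at $\zeta$. One of
$\phi_1(\zeta),\phi_2(\zeta)$ meets the boundary, and Lemma~\ref{basic}(c)
gives a subgroup $\rho_s$ fixing it. Put $\rho^{(j)}=\rho_s$ for this index
$j$, and $\rho^{(j)}=1$ for the other one. Over $S\times\BA^1_s$ consider the
triple $(\phi_1',\phi_2',\gamma)$ with $\phi'_j=\rho^{(j)}\phi_j$.

Let $S'$ classify the factorizations
$z^{\lambda_i}\delta_i(\phi'_1,\gamma\phi'_2)=Q_i'U_i'$, with $Q_i'$ monic of
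degree $r_i$, subject to the following open condition: the zeros of
$P'=z\prod Q'_i$ lie in $C$, and along $PP'=0$ the element $\rho_s$ is regular
and all the $U_i,U_i'$ are units. By Hensel's lemma $S'$ is \'etale over
$S\times\BA^1$. Taking $Q'=Q$, we see that $S'$ contains the line
$L=\zeta\times\BA^1$, as well as a neighborhood of $\zeta'=(\zeta,0)$ in
$S\times0$.

We have the smooth projection $p:S'\to\ol Z$, and a second morphism
$p':S'\to\ol Z$ given by $(*)$. Both contract $L$ to $\zeta$. Near $\zeta'$
they agree, and are \'etale, on the fiber $s=0$. By the fiberwise criterion
$(p',s):S'\to\ol Z\times\BA^1$ is \'etale at $\zeta'$, so $p'$ is smooth
there.

Along $PP'=0$ the maps $\phi_j$ and $\phi'_j$ meet the boundary at the same
points. By Lemma~\ref{basic}(a) these points are common zeros of $P$ and $P'$.
Hence $p^{-1}(Z)=p'^{-1}(Z)$.

\begin{Lem}\label{ratio}
There is a rank one local system $\CM$ on $S'$ such that
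$p'^*\CL\simeq p^*\CL\otimes\CM$ on $p^{-1}(Z)$. Its restriction to $L$ is the
Artin-Schreier sheaf of a nonzero linear function.
\end{Lem}

\begin{proof}
We compute in $\CK_{PP'}$ and mark by primes the objects pulled back by $p'$.
The points $g_1'^{-1}\tilde\xi_{a'}$ and $\rho^{(1)}g_1^{-1}\tilde\xi_a$ of
$\Psi_X(\CK_{PP'})$ are defined on all of $S'$, and both lie over $\phi'_1$.
Their difference represents $\fe'_X-\fe_X$. The same applies to $Y$. Hence
$\CW'-\CW$ extends to a regular function $\CW_0$ on $S'$. On $L$ we have
$g'_j=g_j$ and $a'=a$. So $\CW_0|_L$ is a nonzero multiple of $s$, by
Lemma~\ref{basic}(c). Since $\gamma$ is unchanged, this settles case (S).

In case (K), locally on $p^{-1}(Z)$, choose $\kappa_j\in G(\CO_{PP'})$ taking
the base points to $\phi_j$, and put $\kappa'_j=\rho^{(j)}\kappa_j$. Then
$u=\kappa_1^{-1}g_1^{-1}a^{-1}$ and $v=g_2\kappa_2$. The elements
$$u_0=u^{-1}u'=ag_1(\rho^{(1)})^{-1}g_1'^{-1}a'^{-1},\qquad
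v_0=v'v^{-1}=g_2'\rho^{(2)}g_2^{-1}$$
of $N_-(\CK_{PP'})$ and $N(\CK_{PP'})$ are defined on all of $S'$.
The two lifts of $\gamma$ to be compared are
$$(\kappa_1u)\,h(a)\,(v\kappa_2^{-1})\quad\text{and}\quad
\rho^{(1)}(\kappa_1u)\,u_0h(a')v_0\,(v\kappa_2^{-1})(\rho^{(2)})^{-1}.$$
Here $\kappa_1u$ and $v\kappa_2^{-1}$ are lifts of $g_1^{-1}a^{-1}$ and $g_2$.
The ratio of the two expressions does not change if we use any other lifts,
and lifts exist locally on all of $S'$. So the ratio extends to a unit $F_0$
on $S'$, necessarily constant on $L\simeq\BA^1$. We take
$\CM=\CW_0^*\CL_{\psi_0}\otimes F_0^*\CL_\chi$.
\end{proof}

\subsection{End of the proof}
By smooth base change,
$p'^*\jmath_*\CL\simeq p^*\jmath_*\CL\otimes\CM$ on a Zariski neighborhood of
$\zeta'$. Restrict this to $L$. On a dense open subset of $\BA^1$, the
constant complex with fiber $(\jmath_*\CL)_\zeta$ is then isomorphic to its
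twist by a nontrivial Artin-Schreier sheaf. Hence this fiber is zero. \qed

\section{A dimension estimate (Proof of Theorem~\ref{geom}(2))}

\subsection{Local fibers}
Let $K=k'((t))$, where $k'$ is a field containing $k$. In this section $O$
denotes $k'[[t]]$. For $a\in T(K)$ put $\beta=\ord a\in\Lambda$ and
\begin{align*}
Z_a&=\{g\in S^0:\ g^{-1}\xi_a\in X(O)\},\\
Z_a^\nu&=\{(g_1,g_2):\ g_1^{-1}\xi_a\in X(O),\ g_2\in S^0,\
g_1^{-1}g_2\in\Gr^{-\nu}\}.
\end{align*}
A fiber of $\pi$ is the product of the varieties $Z_a$ at the nonzero roots of
$P$, and of $\bigcup_{\nu\le\lambda}Z_a^\nu$ at $0$. The map $\fe$ is the
product of its local versions.

Suppose that $g\in S^{-\mu}$ and $g^{-1}\xi_a\in\ol X(O)$. By \eqref{equiv} we
have $\delta_i(g^{-1}\xi_a,y)=(at^{-\mu})_i$ for a representative
$g\in t^{-\mu}\sN(K)$. Therefore
\begin{equation}\label{bound}
\mu\le\beta,\qquad\text{and if $\mu=\beta$ then }g^{-1}\xi_a\in X(O).
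\end{equation}

\begin{Lem}\label{rank1}
{\rm(a)} If $\beta=0$, then $Z_a$ is the base point.

{\rm(b)} If $m_i=2$ and $\beta=\alpha_i$, then
$Z_a=\{\sx_i(c):\ord c=-1\}\simeq\BG_m$. The only nonzero coordinate of
$\fe_X$ is $-1/(\check\alpha_i(a)c)$.

{\rm(c)} If $m_i=1$ and $\beta=r\alpha_i$ with $r>0$, then
$Z_a=\{\sx_i(c):b_ic^2+b_{i+1}\in O\}$. It has two geometric points.
\end{Lem}

\begin{proof}
Part (a) follows from Lemma~\ref{basic}(a). In the other cases
Lemma~\ref{basic}(b) shows that every point of $Z_a$ is of the form
$\sx_i(c)$, with $c\in K/O$.

In case (K), $\sx_{-i}(c')\,a\,\sx_i(c)$ is integral if and only if
$\ord c=\ord c'=-1$ and $\check\alpha_i(a)cc'\equiv-1\pmod t$.
In case (S) with $i=n$, the base point is not in $Z_a$, and for $c\notin O$
$$\sx_n(c)\in\sx_{-n}(1/c)\,l(\on{diag}(1,\dots,1,c))\,\sG(O).$$
So $b_nc^2$ must be a unit, and $\fe_X=-1/(b_nc)$. Since
$b_n=\check\alpha_n(a)$, this gives (b).

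In (c) we have $\ord b_i=r=-\ord b_{i+1}$. The condition is that the Gram
matrix of $e_i,\ e_{i+1}+ce_i$ be integral. It says that
$(b_ic)^2\equiv-b_ib_{i+1}\pmod{t^r}$.
\end{proof}

From now on $k'=\bar k$. For an irreducible locally closed subvariety $V$ of
a local fiber we put
$$\df(V)=2\dim V-\dim\fe(V).$$

\begin{Lem}\label{chain}
Let $V\subset S^0$ be irreducible of dimension $e$. Suppose that its closure
meets $S^{-\mu}$ only for $\mu\le\beta'$, for some $\beta'\in\Lambda$. Then
there are irreducible projective varieties
$$\ol V=V_0\supset V_1\supset\dots\supset V_e,\qquad\dim V_j=e-j,$$
with the generic point of $V_j$ in $S^{-\mu_j}$, where
$0=\mu_0<\dots<\mu_e\le\beta'$. In particular $2e\le m(\beta')$.

If moreover $e>0$ and $2e\ge m(\beta')-1$, then all the $\mu_j-\mu_{j-1}$ are
simple coroots of $\sG$, and $\fe_Y$ is nonconstant on $V$.
\end{Lem}

\begin{proof}
Take for $V_{j+1}$ a component of the hyperplane section
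$V_j\setminus S^{-\mu_j}$. Each step increases $m$ by a positive even number,
equal to $2$ only for a simple coroot of $\sG$. If $\mu_1$ is the $i$-th
simple coroot, then $p_i$ is regular at the generic point of $V_1$ and sends
it outside $p_i(S^0)$. So $p_i$ is nonconstant on $V$.
\end{proof}

\begin{Lem}\label{est}
Let $V\subset Z_a$ be irreducible of dimension $e$.

{\rm(a)} We have $2e\le m(\beta)$. If $2e=m(\beta)>0$, then $\fe_X$ is
nonconstant on $V$.

{\rm(b)} If $\beta\ne0$, then $\df(V)\le m(\beta)-1$. Equality is possible
only if $\beta$ is one of the $\alpha_i$.
\end{Lem}

\begin{proof}
By \eqref{bound}, Lemma~\ref{chain} applies with $\beta'=\beta$.

(a) Suppose that $2e=m(\beta)>0$. Then $\mu_e=\beta$, so the point $V_e$
satisfies $g^{-1}\xi_a\in X(O)$. This condition is open in $V_0$. So it holds
generically on every $V_j$, and $\fe_X$ is regular there.

Translation by $t^{\mu_{e-1}}$ preserves $\fe_X$, by \eqref{equiv}. It takes
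a dense open subset of the curve $V_{e-1}$ into $Z_{a'}$, where $\ord a'$ is a
simple coroot of $\sG$. Case (c) of Lemma~\ref{rank1} is excluded, since there
$Z_{a'}$ is finite. So we are in case (b), and $\fe_X$ is nonconstant on
$V_{e-1}$. It is therefore nonconstant on every $V_j$ with $j<e$.

(b) There is nothing to prove if $2e\le m(\beta)-2$. Otherwise, if $e=0$, then
$m(\beta)=1$, so $\beta$ is some $\alpha_i$. If $e>0$, then $\df(V)\le2e-1$ by
Lemma~\ref{chain}. This settles the case $2e=m(\beta)-1$. It also settles the
case $2e=m(\beta)=2$, where $\beta$ is some $\alpha_i$ by the proof of (a).

Finally let $2e=m(\beta)\ge4$, and let $\mu_1$ be the $i$-th simple coroot of
$\sG$. The map $(\fe_X,p_i)$ is regular at the generic point of $V_1$. The
image of $V_1$ has positive dimension by the proof of (a). It lies in the
closure of the image of $V$, and is not dense there, because $p_i(V_1)$ lies
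in the boundary of $p_i(S^0)$. Hence $\dim\fe(V)\ge2$.
\end{proof}

\begin{Lem}\label{marked}
The variety $Z_a^\nu$ is empty unless $\beta+\nu\ge0$. If $\beta+\nu=0$, it is
the single point $(t^\nu,1)$. Otherwise $\df(V)\le m(\beta+\nu)-1$ for every
irreducible $V\subset Z_a^\nu$.
\end{Lem}

\begin{proof}
Consider the part where $g_1\in S^\mu$. There $t^{-\mu}g_1\in Z_{at^\mu}$, and
the fibers of the projection to $g_1$ are isomorphic to
$S^{-\mu}\cap\Gr^{-\nu}$. So $-\beta\le\mu\le\nu$. The first two assertions
follow from Lemma~\ref{rank1}(a) and \S\ref{semi}(2).

For the last one we may shrink $V$ so that $g_1\in S^\mu$ on it. The image of
$V$ has dimension at most $m(\beta+\mu)/2$, by Lemma~\ref{est}. The fibers have
dimension at most $m(\nu-\mu)/2$, by Lemma~\ref{chain} with $\beta'=\nu-\mu$.
If one of these bounds is not attained, we are done. If both are attained,
then one of the two dimensions is positive. Then $\fe_X$ or $\fe_Y$ is
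nonconstant on $V$, by the same two lemmas.
\end{proof}

\subsection{End of the proof}
Fix $Q\in C^\alpha(\bar k)$ such that $P$ has $r$ distinct nonzero roots. Put
$\varepsilon=0$ if $P$ is squarefree, and $\varepsilon=1$ otherwise. Let $Z_Q$
be the fiber of $\pi$ over $(Q,U=1)$, and let $\CL_0$ be the restriction of
$\hat\gamma^*\CA_\lambda$ to it. We view $\fe$ as a map from $Z_Q$ to the
vector space $\CE$ of vectors with entries in $P^{-M}\CO_P/\CO_P$.

Stratify each local factor of $Z_Q$ into irreducible pieces $V$ on which $\fe$
has equidimensional fibers. If a complex on $V$ lives in degrees $\le c$, then
its image under $\fe_!$ lives in perverse degrees $\le c+\df(V)$. The same
holds for products of pieces. Now use Lemmas~\ref{est} and~\ref{marked}, and
the bound on the stalks of $\CA_\lambda$ from \S\ref{ext}. They show that
$\fe_!\CL_0$ lives in perverse degrees $\le m(\alpha)-r-\varepsilon$.

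The Fourier-Deligne transform is exact for the perverse $t$-structure
\cite[\S1.3]{L}. Hence the set of $\vartheta\in\CE^*$ with
\begin{equation}\label{coh}
H^j_c\big(Z_Q,\ \CL_0\otimes(\vartheta\circ\fe)^*\CL_{\psi_0}\big)\ne0
\end{equation}
has codimension at least $j-m(\alpha)+r+\varepsilon$.

Next we show that varying $\vartheta$ is equivalent to varying $U$. There is a
torus $T_X$ acting on $X$, commuting with $\sG$ and preserving the family of
the $\xi_a$. In case (K) it is $T$ acting on the right, and it rescales the
coordinates of $\fe_X$ by the simple roots. In case (S) it is $\BG_m$ acting
by $(B,\varpi)\mapsto(\tau^2B,\tau^n\varpi)$, and it rescales $\fe_X$ by
$\tau^{-2}$. Translation of $(g_1,g_2)$ by $\sT$ rescales $\fe_Y$ by the simple
roots of $\sG$.

So each $\tau\in(T_X\times\sT)(\CO_P/P^M)$ identifies $Z_Q$ with the fiber of
$\pi$ over a point $(Q,U(\tau))$. It identifies the cohomology of $\CL$ on
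that fiber with \eqref{coh}, for a form $\vartheta(\tau)$. The map
$\tau\mapsto U(\tau)$ is a surjective homomorphism. So is
$\tau\mapsto\vartheta(\tau)$, up to translation, onto the open subset of
$\CE^*$ where all coordinates are units. Here we use that the center of $\sG$
has order prime to $q$. Preimages under surjective homomorphisms of algebraic
groups have the same codimension.

The divisors $Q$ of a given type form a variety of dimension $r$. So the
support of $\CH^j(\pi_!\CL)$ over them has dimension at most
$$r+D-(j-m(\alpha)+r+\varepsilon)=d-j-\varepsilon.$$
Thus $\pi_!\CL[d]$ lives in perverse degrees $\le0$, and its restriction to
$\CB\setminus\CB^\circ$ lives in perverse degrees $<0$. By
Theorem~\ref{geom}(1) and Lemma~\ref{smooth}, the same holds for its Verdier
dual. So it is perverse, and is the minimal extension of its restriction to
$\CB^\circ$. It is pure because $\CL$ is pure and $\pi_!\CL=\pi_*\CL$. \qed

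\section{A calculation in rank one (Proof of Theorem~\ref{main})}

Now $G=\on{Spin}(2n+1)$, and $\Lambda'\subset\Lambda$ is spanned by
$2\alpha_1,\dots,2\alpha_{n-1},\alpha_n$. The character $\chi$ is the
quadratic character $\eta$. The relations \eqref{stein} hold in $\widetilde G$
with the quadratic Hilbert symbol. We have $d_i=1$ for $i<n$, $d_n=2$, and
$\Lambda'\cdot\Lambda\subset2\BZ$. Hence $\mu\mapsto h(z^\mu)$ is a Weyl group
equivariant homomorphism on $\Lambda'$, and $h(z^\mu a)=h(z^\mu)h(a)$.

\subsection{Hecke algebras}\label{satake}
The Satake transform on $\widetilde G$ is the injective algebra homomorphism
$$\tilde f\mapsto\sum_\mu q^{-\langle\mu,\check\rho\rangle}
\Big(\int_{N(F)}\tilde f(h(z^\mu)v)\,dv\Big)e^\mu.$$
For dominant $\lambda\in\Lambda'$, let $A_\lambda$ and $\tilde A_\lambda$ be
the trace functions of $\CA_\lambda$ on $\sG(F)$ and on $\widetilde G$.
The functions $q^{-m(\lambda)/2}A_\lambda$, with $m$ as in case (S), form a
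basis of $\CH$. Their Satake transforms are the characters of the irreducible
representations $V_\lambda$ of $SO(2n+1)$; see \cite[\S5.6]{Z}.

\begin{Lem}\label{sat}
The Satake transform of $q^{-\langle\lambda,\check\rho\rangle}\tilde A_\lambda$
is the character of $V_\lambda$.
\end{Lem}

\begin{proof}
We use the twisted Satake equivalence \cite[Theorem~1]{FL}; see \cite{Zh} for
all odd characteristics. Over $\bar k$ it is a tensor equivalence taking the
shifted $\CA_\lambda$ to $V_\lambda$. The compactly supported cohomology along
$N((z))z^\mu$ is concentrated in one degree, and is the weight space
$V_\lambda(\mu)$. So we must show that Frobenius, suitably Tate twisted, acts
trivially on the weight spaces.

Frobenius is a tensor autoequivalence compatible with the weight functors.
So it induces an automorphism of the dual group which is trivial on the
maximal torus, that is, conjugation by an element $s$ of this torus. By
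Schur's lemma it acts on $V_\lambda$ as a multiple of $s$. It is trivial on
the weight $-\lambda$, by our normalization. It remains to check that for
sufficiently regular $\lambda$ it is also trivial on the weights
$\mu-\lambda$, where $\mu=(2/m_i)\alpha_i$; then $s$ is central.

This weight space is the top cohomology of the set of points
$\sx_i(c)z^{\mu-\lambda}$ with
$\ord c=2/m_i-\langle\lambda,\check\alpha_i\rangle$. The relation
$\sx_i(c)=\sx_{-i}(1/c)w_i(c)\sx_{-i}(1/c)$ puts $\sx_i(c)h(z^{\mu-\lambda})$
in the $G(O)$-double coset of $h_i(1/c)h(z^{\mu-\lambda})$. If $i<n$, then
$\ord c$ is even. So by \eqref{stein} this is, for every $i$, the double coset
of $h(z^{-s_i\lambda})$, hence of $h(z^{-\lambda})$. Therefore
$\tilde A_\lambda=1$ at all these points, over every finite extension of $k$.
\end{proof}

\begin{Lem}\label{salie}
Let $f$ be the unit of $\CH$. Then Theorem~\ref{main} holds if $\ord a$ is
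zero or one of the $\alpha_i$.
\end{Lem}

\begin{proof}
If $\ord a=0$, all three terms are $1$. Let $\ord a=\alpha_i$, and put
$B_i=-1/\check\alpha_i(a)$. By \eqref{stein} we have
$h(a)=\varsigma\,h_i(a_i)\tau$ with $\tau\in T(O)$. Here $\varsigma=1$ if $i$
is odd or $i=n$, and $\varsigma=\eta(\check\alpha_i(a)/a_i^2)$ otherwise.

By Lemma~\ref{rank1}(b), $J$ is a sum over the pairs $u=\sx_{-i}(c')$,
$v=\sx_i(B_i/c')$ with $c'\in z^{-1}O^\times/O$. From
$\sx_{-i}(c')=\sx_i(1/c')w_i(-1/c')\sx_i(1/c')$ we get
\begin{align*}
u\,h_i(a_i)\tau\,v&=\sx_i(1/c')\,w_i(-1/c')\,h_i(a_i)\,\tau\\
&=(-c',a_i)^{d_i}\;\sx_i(1/c')\,h_i\big(-1/(a_ic')\big)\,w_i(1)\,\tau.
\end{align*}
All factors after the symbol lie in $G(O)$, and $(-c',a_i)=\eta(a_ic')$.
Put $\epsilon_1=\epsilon$, and $\epsilon_i=1$ for $i>1$. We obtain
$$J=\varsigma\sum_{c'}\eta(a_ic')^{d_i}\,
\psi\big(c'+\epsilon_i^{-1}B_i/c'\big).$$
For $i=n$ this equals $I$, by Lemma~\ref{rank1}(b), and $\Delta(a)=1$.

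Let $i<n$. Then $\epsilon_i^{-1}B_i=-b_{i+1}/b_i$. Recall Sali\'e's formula:
for $B\in k^\times$,
$$\sum_{r\in k^\times}\eta(r)\psi_0(r+B/r)=
\sum_{r\in k}\psi_0(r^2)\sum_{r^2=B}\psi_0(2r).$$
Together with Lemma~\ref{rank1}(c) it gives $J=\varsigma\,\Gamma(a_i)\,I$.
This is the assertion for odd $i$. For even $i$, both sides vanish unless
$B_i$ is a square. In that case $\varsigma=\eta(-1)$, so
$\varsigma\,\Gamma(a_i)=\Gamma(-a_i)$.
\end{proof}

\subsection{End of the proof}
Write $\epsilon=\epsilon_0\tau^2$ with $\epsilon_0\in k^\times$ and
$\tau\in O^\times$. Replacing $(\epsilon,a)$ by
$(\epsilon_0,\ a\cdot(\tau^2,\dots,\tau^2,\tau))$ changes none of
$J,\Delta,I$. So we may assume that $\epsilon\in k^\times$.

We have $\Delta(az^\lambda)=
q^{\langle\lambda,\check\rho\rangle-m(\lambda)/2}\Delta(a)$. By \S\ref{satake}
and Lemma~\ref{sat}, we must therefore prove
\begin{equation}\label{goal}
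J(a,\tilde A_\lambda)=\Delta(az^\lambda)\,I(a,A_\lambda).
\end{equation}
Put $\alpha=\lambda+\ord a$. By Lemma~\ref{marked}, both sides vanish unless
$\alpha\ge0$, and both equal $1$ if $\alpha=0$.

Write $\psi(c)=\psi_0(\Res c\,\omega)$. Both sides of \eqref{goal} are finite
sums, so we may take $\omega$ to be a polynomial $1$-form. Let $C$ be the
complement of its zeros. Let $\pi^K_!\CL^K$ and $\pi^S_!\CL^S$ be the
complexes on $\CB$ attached to $(\alpha,\lambda)$ in the two cases, with the
forms $\theta$ of \S\ref{kl} and \S\ref{sieg}. By the trace formula, their
Frobenius traces are products of the integrals $J$, respectively $I$, over the
closed points of $P=0$. The test function is $\tilde A_\lambda$, respectively
$A_\lambda$, at the point $0$, and the unit elsewhere.

On the vector bundle $\bigoplus_{i<n}\CO_P/Q_i$ over $\CB$ consider the
nondegenerate quadratic form
$$(R_i)\mapsto\sum_{i<n}(-1)^{i+1}\Res_{Q_i=0}\frac{R_i^2\,\omega}{Q_iU_i}.$$
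Let $\CG$ be the direct image with compact support of its Artin-Schreier
sheaf. It is a pure local system of rank one, placed in degree
$\sum_{i<n}r_i=\dim Z^K-\dim Z^S$. Its Frobenius trace is the product of the
local factors $\Delta(az^\lambda)$. At a point other than $0$ this factor
equals $\Delta(a)$, because $\lambda_i$ is even for $i<n$.

By Theorem~\ref{geom}, the complexes $\pi^K_!\CL^K$ and
$\CG\otimes\pi^S_!\CL^S$, shifted by $\dim Z^K$, are pure minimal extensions
from $\CB^\circ$. On $\CB^\circ$ they have the same traces over all finite
extensions of $k$. This follows from Lemma~\ref{salie} and the case $\alpha=0$
of \eqref{goal}. So on $\CB^\circ$ they have the same Jordan-H\"older factors
\cite[Th\'eor\`eme~1.1.2]{L}. Pure perverse sheaves are geometrically
semisimple \cite[5.3.8]{BBD}, so minimal extension preserves their
Jordan-H\"older series. Hence the traces agree on all of $\CB$. At the point
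$Q_i=z^{r_i}$, $U_i=a_iz^{\lambda_i-r_i}$ this is \eqref{goal}. \qed

\section{Appendix}

Here we derive a global identity from Theorem~\ref{main}.

\subsection{Poincar\'e series}
Let $\BF$ be a global function field of odd characteristic, with adeles $\bA$.
Fix a nontrivial character $\psi$ of $\bA/\BF$ and an element
$\epsilon\in\BF^\times$. Let $S$ be a nonempty finite set of places outside
which $\psi$ is unramified and $\epsilon$ is a unit. Define $X$ and $\Psi_X$
over $\BF$ as in case (S).

For $x\in S$ let $\Phi_x$ be a smooth $\psi_x$-equivariant function on
$\Psi_X(\BF_x)$, supported over a compact subset of the open set
$\sN(\BF_x)\times T(\BF_x)\subset X(\BF_x)$. Let $\tilde f_x$ be a smooth
genuine function with compact support over the big cell of $G(\BF_x)$.
Their integrals $I$ and $J$ are defined as before, with $\Phi_a(g)$ replaced
by $\Phi_x(g^{-1}\tilde\xi_a)$. We define $\Gamma(c)$ at $x$ as $|c|^{-1/2}$
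times the Weil index of $r\mapsto\psi_x(cr^2)$. We assume that $J=\Delta I$ at
every $x\in S$. Every $\Phi_x$ admits such an $\tilde f_x$, and conversely,
since both integrals range over all of $C_c^\infty(T(\BF_x))$.

Outside $S$ we take the unramified test functions, and we form
\begin{gather*}
\Theta(g)=\sum_{\xi\in X(\BF)}\Phi(g^{-1}\tilde\xi),\\
\mathcal P(g)=\int_{N_-(\bA)/N_-(\BF)}\sum_{\gamma\in G(\BF)}
\tilde f(u\gamma g)\,\psi\Big(\sum u_i\Big)\,du,
\end{gather*}
where $\tilde\xi\in\Psi_X(\BF)$ lifts $\xi$. For a cusp form $\varphi$ on
$Sp(2n)$, the product $\langle\Theta,\varphi\rangle$ unfolds into Siegel
periods of translates of $\bar\varphi$, summed over the quadratic forms of
determinant $\epsilon$ modulo squares. Likewise
$\langle\mathcal P,\tilde\varphi\rangle$ unfolds into the first Whittaker
coefficient of $\tilde\varphi$. Let $W$ and $W_\epsilon$ be the Whittaker
coefficients on $Sp(2n)$ and on $\widetilde G$ for the characters of $\sN$ and
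$N$ used in \S\ref{sieg} and \S\ref{kl}.

Fix levels, maximal outside $S$, under which $\Theta$ and $\mathcal P$ are
invariant. Let $\CH^S$ be the spherical Hecke algebra of $Sp(2n)$ outside $S$.
A character $\pi$ of $\CH^S$ occurring in cusp forms is called {\em isolated}
if some $f_\pi\in\CH^S$ acts on $L^2$, at this level, as the orthogonal
projection onto the cuspidal $\pi$-eigenspace.

\begin{Cor}
For every isolated $\pi$ we have
$$\sum_\varphi\langle\Theta,\varphi\rangle\,W(\varphi)=
\sum_{\tilde\varphi}\langle\mathcal P,\tilde\varphi\rangle\,
W_\epsilon(\tilde\varphi).$$
Here $\varphi$ runs over an orthonormal basis of the cuspidal
$\pi$-eigenspace on $Sp(2n)$. The form $\tilde\varphi$ runs over an
orthonormal basis of the $\pi$-eigenspace in the genuine part of
$L^2(G(\BF)\backslash\widetilde G(\bA))$.
\end{Cor}

\begin{proof}
Let $f\in\CH^S$. By the support conditions, $W(\Theta*f)$ and
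$W_\epsilon(\mathcal P*\tilde f)$ unfold into the sums over $a\in T(\BF)$ of
$\prod_xI$ and of $\prod_xJ$. Weil's product formula gives
$\prod_x\Delta(a)=1$. So Theorem~\ref{main} implies
$$W(\Theta*f)=W_\epsilon(\mathcal P*\tilde f).$$

The function $\mathcal P$ has compact support, and $W_\epsilon$ is the inner
product with a function of compact support. By the spectral theorem the right
side is $\int\pi'(f)\,d\mu(\pi')$, where $\mu$ is a compactly supported complex
measure on the $*$-characters $\pi'$ of $\CH^S$. The mass $\mu(\{\pi\})$ is the
right side of the corollary.

Cusp forms have compact support, so by transposition $f_\pi$ acts as the same
projection on all functions. Replace $f$ by $f_\pi*f$. The left side becomes
$\pi(f)\,c$, where $c$ is the left side of the corollary. By the
Stone-Weierstrass theorem, $\pi'(f_\pi)\,d\mu(\pi')$ is $c$ times the point
mass at $\pi$. Since $\pi(f_\pi)=1$, we get $\mu(\{\pi\})=c$.
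\end{proof}

\end{document}
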